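\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\tp}{^{\mathsf T}}
\title{A Lov\'asz-Type Bound for the Sperner Capacity of Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
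\begin{document}
\maketitle

\begin{abstract}
For a digraph $D$, let $\Sigma(D)$ be its Sperner capacity, the directed
analogue of the Shannon capacity. We prove that $\Sigma(D)\leq2\|M\|$
for every matrix $M$ with entries in $[-1,1]$ that equals $1$ on the
diagonal and on the arcs of $D$. This is a directed counterpart of
Lov\'asz's eigenvalue bound, and it also holds for products of different
digraphs. It gives $\Sigma(D)\leq(4+o(1))\sqrt n$ for almost all
$n$-vertex tournaments, and it places the capacity of the Paley
tournament of order $q$ between $\sqrt q$ and $2\sqrt{q+1}$.
The proof is a rank argument over a $C^*$-algebra with a trace.

As an application, we show that for every squarefree $m$, a subset of
$\Z/m\Z$ in which no two distinct elements differ by a square has at most
$m^{1/2+o(1)}$ elements.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $D$ be a finite digraph without loops, in which two vertices may be
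joined in both directions. We denote its vertex set by $V(D)$ and its
adjacency matrix by $A_D$, and we write $i\to j$ if $(i,j)$ is an arc.
For digraphs $D_1,\ldots,D_k$ and tuples
$x,y\in V(D_1)\times\cdots\times V(D_k)$, we write $x\to y$ if
$x_t\to y_t$ for at least one $t$. A set of tuples is a
\emph{Sperner code} if $x\to y$ for every ordered pair of distinct
members. A sequence of tuples $x^{(1)},\ldots,x^{(N)}$ is
\emph{transitive} if $x^{(g)}\to x^{(h)}$ whenever $g<h$. Every ordering
of a Sperner code is thus a transitive sequence.

Let $w_k(D)$ be the largest size of a Sperner code when
$D_1=\cdots=D_k=D$. The \emph{Sperner capacity} of Gargano, K\"orner,
and Vaccaro~\cite{GKV} is
\begin{equation}\label{eq:capacity}
 \Sigma(D)\triangleq\sup_{k\geq1}w_k(D)^{1/k}.
\end{equation}
If the arcs of $D$ are the ordered pairs of distinct nonadjacent vertices
of a graph $G$, then $w_1(D)$ is the independence number $\alpha(G)$, and
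$\Sigma(D)$ is the Shannon capacity of $G$. In this symmetric case the
capacity has the following spectral bound~\cite[Theorems~1 and~3]{Lovasz}.

\begin{theorem}[Lov\'asz bound]\label{thm:lovasz}
Suppose that $A_D$ is symmetric. If $M$ is a real symmetric matrix with
$M_{ij}=1$ whenever $i=j$ or $i\to j$, then
$\Sigma(D)\leq\lambda_{\max}(M)$.
\end{theorem}

The other two classical linear-algebraic bounds on $\alpha(G)$ are the
inertia bound and Haemers' rank bound~\cite{Haemers}. Both are weak for
the random graph $G(n,1/2)$. Chen and Zhang~\cite{CZ} recently proved that
its optimal inertia bound has order $n/\log n$, and the rank bound has the
same order over any field~\cite{GRW,ABGMM}. In contrast,
Theorem~\ref{thm:lovasz} gives $O(\sqrt n)$~\cite{Juhasz}.

The rank bound carries over to digraphs. Calderbank, Frankl, Graham, Li,
and Shepp~\cite{CFGLS} and Blokhuis~\cite{Blokhuis} used it to show that
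the cyclic triangle has capacity $2$. Alon~\cite{Alon} proved that
$\Sigma(D)\leq d+1$ if all outdegrees are at most $d$, and K\"orner,
Pilotto, and Simonyi~\cite{KPS} refined this with the local chromatic
number. The proof of Theorem~\ref{thm:lovasz}, however, uses tensor powers
of a positive semidefinite matrix that vanishes on the arcs. Such a
matrix also vanishes on the reversed arcs, so for a tournament it gives
only the trivial bound $n$.

\begin{question}\label{ques:spectral}
Is there a spectral upper bound on $\Sigma(D)$ that takes the directions
of the arcs into account? In particular, do random tournaments and Paley
tournaments on $n$ vertices have capacity $O(\sqrt n)$?
\end{question}

We answer both parts affirmatively. Call a real matrix $M$ indexed by
$V(D)$ \emph{admissible} for $D$ if
\begin{equation}\label{eq:admissible}
 |M_{ij}|\leq1\quad\text{for all }i,j,
 \qquad
 M_{ij}=1\quad\text{whenever $i=j$ or $i\to j$}.
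\end{equation}
No symmetry is required. We write $\|M\|$ for the largest singular value
of $M$.

\begin{theorem}\label{thm:main}
Let $M_t$ be admissible for $D_t$, where $1\leq t\leq k$. Every transitive
sequence in $V(D_1)\times\cdots\times V(D_k)$ has length at most
$\prod_{t=1}^k2\|M_t\|$. In particular, if $M$ is admissible for $D$, then
\begin{equation}\label{eq:main}
 \Sigma(D)\leq2\|M\|.
\end{equation}
\end{theorem}

Minimizing $\|M\|$ subject to~\eqref{eq:admissible} is a semidefinite
program. The factor $2$ cannot be replaced by any number below $\pi/2$;
see Remark~\ref{rem:limits}. Because of the condition $|M_{ij}|\leq1$, the
bound is of interest when at most about half of the ordered pairs are
arcs. This includes all digraphs without opposite arcs, for which
$I+A_D-A_D\tp$ is admissible.

\subsection{The capacity of random and Paley tournaments}

For random tournaments and for Paley tournaments, Alon's outdegree bound
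is about $n/2$. To our knowledge, no bound of the form $n^{1-c}$ with
$c>0$ was known for a random tournament. On the other side,
Alon~\cite{Alon} constructed tournaments of capacity $\Omega(\sqrt n)$
whose transitive subtournaments have only $O(\log n)$ vertices. Thus a
good estimate for one factor need not survive in products.

\begin{theorem}\label{thm:tournaments}
The following statements hold.
\begin{enumerate}
\item\label{item:random}
If $D$ is a uniformly random tournament, or a uniformly random digraph,
on $n$ vertices, then $\Sigma(D)\leq(4+o(1))\sqrt n$ with probability
tending to one.
\item\label{item:paley}
For every prime power $q\equiv3\pmod4$, the Paley tournament $D_q$
satisfies
\[
 \sqrt q\leq\Sigma(D_q)\leq2\sqrt{q+1}.
\]
\end{enumerate}
\end{theorem}

Part~\ref{item:paley} determines the order of the capacity of the Paley
tournaments. Part~\ref{item:random} matches the order of the Lov\'asz
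bound for $G(n,1/2)$. The capacity of a random tournament may well be
logarithmic, and our method cannot decide this.

\subsection{Sets without square differences modulo \texorpdfstring{$m$}{m}}

Let $R(m)$ be the largest size of a subset of $\Z/m\Z$ in which no two
distinct elements differ by a square. For squarefree $m$, such sets are
the input to Ruzsa's construction~\cite{Ruzsa} of large
square-difference-free sets of integers. If $m$ is squarefree and all its
prime factors are $1$ modulo $4$, then the problem is symmetric and
$R(m)\leq\sqrt m$; see the account of the work of Matolcsi and Ruzsa
in~\cite[Section~1]{Gabdullin}. Each prime factor that is $3$ modulo $4$
contributes a Paley tournament instead of a graph.

For general squarefree $m$ with $\omega$ prime factors,
Gabdullin~\cite{Gabdullin} proved $R(m)\leq\sqrt m\,(3\omega)^{3\omega/2}$.
This is $m^{1/2+o(1)}$ if $\omega=o(\log m/\log\log m)$, but it is trivial
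when $m$ is the product of the first $\omega$ primes. Ford and
Gabdullin~\cite{FG} went slightly below $\sqrt m$ for almost all $m$.
For every $m$, the recent power saving in the Furstenberg--S\'ark\"ozy
theorem~\cite{OpenAI} implies $R(m)=O(m^{1-c})$ for some absolute $c>0$.
Theorem~\ref{thm:main} gives the exponent $1/2$ for all squarefree moduli.

\begin{theorem}\label{thm:squares}
For every squarefree $m\geq3$,
\[
 R(m)\leq\prod_{\substack{p\mid m\\p\text{ odd prime}}}2\bigl(1+\sqrt p\bigr)
 \leq m^{1/2+O(1/\log\log m)}.
\]
\end{theorem}

When $m$ is a prime that is $1$ modulo $4$, $R(m)$ is the clique number of
the Paley graph. A smaller exponent in Theorem~\ref{thm:squares} would
therefore break the square-root barrier for that problem by a power.

Our proof of Theorem~\ref{thm:main} is a rank argument in which the matrix
entries lie in a $C^*$-algebra with a trace. For undirected graphs, this
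form of Haemers' bound was introduced by Gao, Gribling, and Li~\cite{GGL}.
The lower bounds of~\cite{CZ,GRW,ABGMM} concern scalar entries and do not
apply to it. We build the algebra from the matrix $M$, using the twisted
Fock spaces of Bo\.zejko and Speicher~\cite{BS}. Our choice of twist is
modelled on the biunitary associated with a Hadamard matrix in subfactor
theory~\cite{JS}. It was suggested by the theorem of Chan and
Martin~\cite{CM} and Gromada~\cite{Gromada} that Hadamard graphs of the
same order are quantum isomorphic.

Section~\ref{sec:preliminaries} contains the rank argument and the facts
that we need about Fock spaces. In Section~\ref{sec:proof} we construct
the algebra and prove Theorem~\ref{thm:main}.
Section~\ref{sec:applications} derives a directed ratio bound and
Theorems~\ref{thm:tournaments} and~\ref{thm:squares}.

\section{Preliminaries}\label{sec:preliminaries}

\paragraph{Notation.}
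We write $[n]=\{1,\ldots,n\}$, and we use $I$ for an identity matrix or
operator and $J$ for an all-ones matrix. Norms of matrices are operator
norms, and $[X,Y]=XY-YX$. Inner products are linear in the second
argument. A \emph{tracial algebra} is a unital $C^*$-algebra $\cA$ with a
state $\tau$ such that $\tau(XY)=\tau(YX)$ for all $X,Y\in\cA$. For a
square matrix $Z$ over $\cA$, put $\Tr Z=\sum_i\tau(Z_{ii})$. This
functional is positive, and $\Tr(W^*W)=\Tr(WW^*)$ for every rectangular
matrix $W$ over $\cA$.

\subsection{Representations over tracial algebras}

\begin{definition}\label{def:representation}
Let $a,b\geq1$ be integers. An \emph{$(a,b)$-representation} of $D$
consists of a tracial algebra $\cA$ and matrices $P_i\in\cA^{b\times a}$
and $Q_i\in\cA^{a\times b}$, for $i\in V(D)$, such that
\[
 P_iQ_i=I\quad\text{for all }i,
 \qquad
 P_iQ_j=0\quad\text{whenever }i\to j.
\]
\end{definition}

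The next lemma is the rank argument of~\cite{Haemers,CFGLS}, carried out
with traces as in~\cite{GGL}.

\begin{lemma}\label{lem:rank}
Suppose that $D_t$ has an $(a_t,b_t)$-representation for $1\leq t\leq k$.
Then every transitive sequence in $V(D_1)\times\cdots\times V(D_k)$ has
length at most $\prod_ta_t/b_t$.
\end{lemma}

\begin{proof}
Denote the matrices of the $t$th representation by $P^t_i$ and $Q^t_i$.
The minimal tensor product $\cA$ of the $k$ algebras is tracial under the
product state. Put $a=\prod_ta_t$ and $b=\prod_tb_t$. For a tuple $x$,
form the Kronecker products
\[
 P_x=\bigotimes_{t=1}^kP^t_{x_t}\in\cA^{b\times a},
 \qquad
 Q_x=\bigotimes_{t=1}^kQ^t_{x_t}\in\cA^{a\times b}.
\]
Since $P_xQ_y=\bigotimes_tP^t_{x_t}Q^t_{y_t}$, we have $P_xQ_x=I$, and
$P_xQ_y=0$ if $x\to y$.

Let $x^{(1)},\ldots,x^{(N)}$ be transitive. Stack the matrices
$P_{x^{(g)}}$ vertically to obtain $P\in\cA^{Nb\times a}$, and place the
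matrices $Q_{x^{(h)}}$ side by side to obtain $Q\in\cA^{a\times Nb}$.
The product $PQ$ is block lower triangular with identity diagonal blocks,
so it is invertible. Hence $Q$ has a left inverse $L$, and
$I=Q^*L^*LQ\leq\|L\|^2Q^*Q$. Therefore $W=Q(Q^*Q)^{-1/2}$ is a matrix over
$\cA$ with $W^*W=I$. The $a\times a$ matrix $WW^*$ is a projection, so
\[
 Nb=\Tr(W^*W)=\Tr(WW^*)\leq a.\qedhere
\]
\end{proof}

\subsection{Twisted Fock spaces with two colors}

Let $H$ be a finite-dimensional Hilbert space and $T$ an operator on
$H\otimes H$. On a tensor power of $H$, let $T_h$ act as $T$ on the factors
$h$ and $h+1$, and as the identity on the others. For $m\geq1$, define
operators on $H^{\otimes m}$ by
\[
 \begin{aligned}
 R_m&=I+T_1+T_1T_2+\cdots+T_1T_2\cdots T_{m-1},\\
 R'_m&=I+T_{m-1}+T_{m-1}T_{m-2}+\cdots+T_{m-1}T_{m-2}\cdots T_1.
 \end{aligned}
\]
We use the following result of Bo\.zejko and Speicher.

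\begin{lemma}[\cite{BS}]\label{lem:BS}
Suppose that $T=T^*$, $\|T\|\leq1$, and $T_1T_2T_1=T_2T_1T_2$. There are
positive semidefinite operators $\Pi_m$ on $H^{\otimes m}$, for $m\geq0$,
such that $\Pi_0=1$ and
\begin{equation}\label{eq:factorization}
 \Pi_{m+1}=(I\otimes\Pi_m)R_{m+1}=(\Pi_m\otimes I)R'_{m+1}.
\end{equation}
\end{lemma}

Here $\Pi_m$ is the sum, over all permutations of $[m]$, of the product of
the $T_h$ along a reduced word. Its positivity
is~\cite[Theorem~2.2]{BS}. The two identities
in~\eqref{eq:factorization} are the coset factorizations
of~\cite[Section~2]{BS} for the stabilizers of the first and the last
position.

Now let $H$ have an orthonormal basis $\cL$, whose elements we call
\emph{letters}, and suppose that each letter is colored red or blue.
Write $H=H_{\rm r}\oplus H_{\rm b}$ accordingly. A \emph{two-color twist}
is a self-adjoint contraction $T$ on $H\otimes H$ that vanishes on
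$H_{\rm r}\otimes H_{\rm r}$ and $H_{\rm b}\otimes H_{\rm b}$, and maps
each of $H_{\rm r}\otimes H_{\rm b}$ and $H_{\rm b}\otimes H_{\rm r}$ into
the other. A \emph{word} is a tensor product of letters, and $\Omega$ is
the empty word. The linear map $\partial_e$ deletes the first letter of a
word that begins with $e$ and sends all other words to zero. The map
$\partial'_e$ does the same with the last letter.

\begin{lemma}\label{lem:Fock}
Let $T$ be a two-color twist. There is a Hilbert space $\cF$ containing a
quotient of $\bigoplus_{m\geq0}H^{\otimes m}$ as a dense subspace, with
$\|\Omega\|=1$, such that the following hold for all letters $e,f$.
\begin{enumerate}
\item\label{item:null}
If $\xi\in H\otimes H$ and $T\xi=-\xi$, then $\xi=0$ in $\cF$.
\item\label{item:relation}
The maps $\ell_e\xi=e\otimes\xi$ and $\ell'_e\xi=\xi\otimes e$ extend to
isometries of $\cF$ whose adjoints annihilate $\Omega$, and
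\begin{equation}\label{eq:relation}
 \ell_e^*\ell_f=\delta_{ef}I+
 \sum_{g,h\in\cL}\langle e\otimes g,T(f\otimes h)\rangle\,\ell_g\ell_h^*.
\end{equation}
Here the inner product is that of $H\otimes H$. In particular,
$\ell_e^*\ell_f=\delta_{ef}I$ if $e$ and $f$ have the same color.
\item\label{item:commutators}
For $m\geq0$ and $\xi\in H^{\otimes m}$,
\[
 [\ell_e^*,\ell'_f]\,\xi=\partial_eT_1\cdots T_m(\xi\otimes f),
 \qquad
 [(\ell'_f)^*,\ell_e]\,\xi=\partial'_fT_m\cdots T_1(e\otimes\xi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each application of $T$ exchanges two adjacent colors, and gives zero if
they are equal. On a word of length three, each of $T_1T_2T_1$ and
$T_2T_1T_2$ exchanges all three pairs. Two of the three colors coincide,
so both products are zero. Lemma~\ref{lem:BS} therefore applies.
Equip $H^{\otimes m}$ with the form $\langle\xi,\Pi_m\eta\rangle$, make
different tensor powers orthogonal, divide by the null vectors, and
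complete. This defines $\cF$. Since $\Pi_2=I+T$, part~\ref{item:null}
follows.

By~\eqref{eq:factorization}, the maps $\ell_e$ and $\ell'_e$ have adjoints
with respect to this form. They vanish on $\Omega$, and on
$H^{\otimes m}$ with $m\geq1$ they are
\begin{equation}\label{eq:adjoints}
 \ell_e^*=\partial_eR_m,\qquad(\ell'_e)^*=\partial'_eR'_m.
\end{equation}
For $m\geq1$ and $\xi\in H^{\otimes m}$, we have
$R_{m+1}=I+T_1(I\otimes R_m)$ and $R_m\xi=\sum_hh\otimes\ell_h^*\xi$.
Hence
\[
 \ell_e^*\ell_f\xi
 =\delta_{ef}\xi+\sum_{h\in\cL}\partial_eT_1(f\otimes h\otimes\ell_h^*\xi).
\]
This is~\eqref{eq:relation}, which also holds on $\Omega$. Every word in
$T(f\otimes h)$ begins with a letter of the color opposite to that of $f$,
so the sum vanishes if $e$ and $f$ have the same color. In particular,
$\ell_e$ preserves the form and extends to an isometry of $\cF$. The same
calculation with $R'_{m+1}=I+T_m(R'_m\otimes I)$ shows that $\ell'_e$ is an
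isometry.

For $m\geq1$, part~\ref{item:commutators} follows
from~\eqref{eq:adjoints} and the identities
\[
 R_{m+1}=R_m\otimes I+T_1\cdots T_m,
 \qquad
 R'_{m+1}=I\otimes R'_m+T_m\cdots T_1.
\]
For $\xi=\Omega$, both commutators give $\delta_{ef}\Omega$, as required.
\end{proof}

\section{Proof of Theorem~\texorpdfstring{\ref{thm:main}}{1.3}}\label{sec:proof}

We construct two block matrices, each of which factors through a small
number of coordinates. Their $(i,j)$ blocks are equal or opposite, as
prescribed by a given matrix $E$, so their sum has prescribed zero blocks.
The number of coordinates needed is governed by $\|E\|$.

\begin{theorem}\label{thm:pattern}
Let $E$ be a real $n\times n$ matrix with entries in $[-1,1]$, and let
$r,s$ be positive integers such that
\begin{equation}\label{eq:parameters}
 s\geq(r+1)\|E\|,\qquad s\geq16(r+1)^3.
\end{equation}
There are a tracial algebra $\cA$ and matrices
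$U_i\in\cA^{(r+1)\times2s}$ and $V_j\in\cA^{2s\times r}$, for
$i,j\in[n]$, such that $U_iV_j=0$ whenever $E_{ij}=-1$, and $U_iV_j$ has a
left inverse over $\cA$ whenever $E_{ij}=1$.
\end{theorem}

We fix $E,r,s$ as in this theorem until its proof is complete.

\subsection{A twist defined by weighted squares}

Take four disjoint sets, indexed modulo $4$:
\[
 X_0\cong[n]\times[r+1],\qquad X_1\cong[s],\qquad
 X_2\cong[n]\times[r],\qquad X_3\cong[s].
\]
Let $X_0(i)$ and $X_2(i)$ be the subsets of $X_0$ and $X_2$ with first
coordinate $i$. The letters are the ordered pairs $xy$ with $x\in X_c$ and
$y\in X_{c\pm1}$ for some $c$. The reverse of $e=xy$ is $\bar e=yx$.
A letter is red if it joins $X_0$ and $X_1$ or joins $X_2$ and $X_3$, in
either direction. The other letters are blue.

A \emph{square} is a quadruple $(x,y,z,w)$ that has one point in each of
the four sets and for which $xy$, $yz$, $zw$, and $wx$ are letters.
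If its points in $X_0$ and $X_2$ belong to $X_0(i)$ and $X_2(j)$, give it
the weight
\[
 \gamma(x,y,z,w)=E_{ij}/s.
\]
Put $\gamma=0$ on all other quadruples. The function $\gamma$ is invariant
under cyclic shifts and under reversal. Define
\begin{equation}\label{eq:twist}
 T(xy\otimes y'z)
 =\delta_{yy'}\sum_w\gamma(x,y,z,w)\;xw\otimes wz,
\end{equation}
where the sum is over the $w$ for which $(x,y,z,w)$ is a square. Thus $T$
replaces two consecutive sides of a square by the other two.

\begin{lemma}\label{lem:twist}
The operator $T$ is a two-color twist.
\end{lemma}

\begin{proof}
The colors alternate around every square, which gives the conditions on
colors. For $x\in X_c$ and $z\in X_{c+2}$, let $H_{xz}$ be the span of the
words $xy\otimes yz$ with $y\in X_{c+1}\cup X_{c-1}$. These subspaces are
mutually orthogonal and invariant under $T$, and $T$ vanishes on the
orthogonal complement of their sum. Since
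$\gamma(x,y,z,w)=\gamma(x,w,z,y)$, the matrix of $T$ on $H_{xz}$ is
\[
 \begin{pmatrix}0&K\\K\tp&0\end{pmatrix},
 \qquad
 K=\bigl(\gamma(x,y,z,w)\bigr)_{y\in X_{c+1},\,w\in X_{c-1}}.
\]
Hence $T$ is self-adjoint. If $c$ is even, then $K$ is an $s\times s$
matrix all of whose entries equal $E_{ij}/s$ for one pair $i,j$, so
$\|K\|=|E_{ij}|\leq1$. If $c$ is odd, then $K$ or $K\tp$ equals
$s^{-1}E\otimes J$, where $J$ has size $(r+1)\times r$. In this case
$\|K\|=\|E\|\sqrt{r(r+1)}/s\leq1$ by~\eqref{eq:parameters}.
\end{proof}

Let $\cF$ be the space given by Lemma~\ref{lem:Fock}. For every letter
$e$, put
\[
 c_e=\ell_e+\ell_{\bar e}^*,\qquad c'_e=\ell'_e+(\ell'_{\bar e})^*.
\]
Then $c_e^*=c_{\bar e}$ and $(c'_e)^*=c'_{\bar e}$. Let $\cA$ be the unital
$C^*$-algebra generated by the operators $c_e$. The next lemma follows the
usual argument for traces on twisted Fock spaces;
compare~\cite[Section~4]{BS}.

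\begin{lemma}\label{lem:trace}
The state $\tau(Y)=\langle\Omega,Y\Omega\rangle$ is a trace on $\cA$.
If $Y\in\cA$ and $Y\Omega=0$, then $Y=0$.
\end{lemma}

\begin{proof}
We first show that $c_e$ commutes with $c'_f$ for all letters $e,f$.
The operators $\ell_e$ and $\ell'_f$ commute, and so do
$\ell_{\bar e}^*$ and $(\ell'_{\bar f})^*$. By
Lemma~\ref{lem:Fock}(\ref{item:commutators}), a word $\xi$ of length $m$
therefore satisfies
\begin{equation}\label{eq:commutator}
 [c_e,c'_f]\,\xi
 =\partial_{\bar e}T_1\cdots T_m(\xi\otimes f)
  -\partial'_{\bar f}T_m\cdots T_1(e\otimes\xi).
\end{equation}
For $m=0$ both terms equal $\delta_{\bar ef}\Omega$. Let $m\geq1$, and let
$\eta$ be a word of length $m$. Applying~\eqref{eq:twist} repeatedly, we
see that $\eta$ can occur in either term only if there are points
$x_0,\ldots,x_m$ and $y_0,\ldots,y_m$ with
\[
 \xi=x_0x_1\otimes\cdots\otimes x_{m-1}x_m,\quad
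 \eta=y_0y_1\otimes\cdots\otimes y_{m-1}y_m,\quad
 e=y_0x_0,\quad f=x_my_m.
\]
In the first term, $T_h$ then replaces $x_{h-1}x_h\otimes x_hy_h$ by
$x_{h-1}y_{h-1}\otimes y_{h-1}y_h$, for $h=m,\ldots,1$. In the second, it
replaces $y_{h-1}x_{h-1}\otimes x_{h-1}x_h$ by
$y_{h-1}y_h\otimes y_hx_h$, for $h=1,\ldots,m$. The coefficients of $\eta$
in the two terms are thus
\[
 \prod_{h=1}^m\gamma(x_{h-1},x_h,y_h,y_{h-1})
 \qquad\text{and}\qquad
 \prod_{h=1}^m\gamma(y_{h-1},x_{h-1},x_h,y_h).
\]
They are equal by the cyclic invariance of $\gamma$. Hence
\eqref{eq:commutator} vanishes, and every $c'_f$ commutes with $\cA$.

Since $c_e\Omega=e=c'_e\Omega$ for every letter $e$, each $Y\in\cA$
satisfies
\[
 \tau(c_eY)=\langle c'_{\bar e}\Omega,Y\Omega\rangle
 =\langle\Omega,c'_eY\Omega\rangle
 =\langle\Omega,Yc'_e\Omega\rangle=\tau(Yc_e).
\]
The $c_e$ generate $\cA$, so $\tau$ is a trace.

The vector $c'_{f_m}\cdots c'_{f_1}\Omega$ equals
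$f_1\otimes\cdots\otimes f_m$ plus a combination of shorter words.
These vectors therefore span a dense subspace of $\cF$. If $Y\in\cA$
annihilates $\Omega$, then it annihilates all of them, because it commutes
with every $c'_f$. Thus $Y=0$.
\end{proof}

\subsection{Zero blocks and left-invertible blocks}

For $i,j\in[n]$, define two $(r+1)\times r$ matrices over $\cA$, with rows
indexed by $x\in X_0(i)$ and columns by $z\in X_2(j)$:
\[
 B_{ij}=\Bigl(\sum_{y\in X_1}c_{xy}c_{yz}\Bigr)_{x,z},
 \qquad
 B'_{ij}=\Bigl(\sum_{w\in X_3}c_{xw}c_{wz}\Bigr)_{x,z}.
\]

\begin{lemma}\label{lem:equal}
If $E_{ij}\in\{-1,1\}$, then $B'_{ij}=E_{ij}B_{ij}$.
\end{lemma}

\begin{proof}
Fix $x\in X_0(i)$ and $z\in X_2(j)$. Since $x\neq z$, the $(x,z)$ entries
of $B_{ij}$ and $B'_{ij}$ send $\Omega$ to
\[
 \xi=\sum_{y\in X_1}xy\otimes yz
 \qquad\text{and}\qquad
 \xi'=\sum_{w\in X_3}xw\otimes wz,
\]
respectively. By~\eqref{eq:twist}, $T\xi=E_{ij}\xi'$ and
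$T\xi'=E_{ij}\xi$. As $E_{ij}^2=1$, the operator $T$ sends
$\xi'-E_{ij}\xi$ to its negative. This vector is zero in $\cF$ by
Lemma~\ref{lem:Fock}(\ref{item:null}). By Lemma~\ref{lem:trace}, the
$(x,z)$ entry of $B'_{ij}-E_{ij}B_{ij}$ is zero.
\end{proof}

The extra row of $B_{ij}$ is used in the following lemma.

\begin{lemma}\label{lem:invertible}
Every matrix $B_{ij}$ has a left inverse over $\cA$.
\end{lemma}

\begin{proof}
Regard $B_{ij}$ as an operator from $\cF^r$ to $\cF^{r+1}$. Expanding
$c_{xy}c_{yz}=(\ell_{xy}+\ell_{yx}^*)(\ell_{yz}+\ell_{zy}^*)$ gives
$B_{ij}=Z_1+Z_2+Z_3+Z_4$, where the $(x,z)$ entries of the four summands
are
\[
 \sum_{y\in X_1}\ell_{xy}\ell_{yz},\qquad
 \sum_{y\in X_1}\ell_{yx}^*\ell_{zy}^*,\qquad
 \sum_{y\in X_1}\ell_{xy}\ell_{zy}^*,\qquad
 \sum_{y\in X_1}\ell_{yx}^*\ell_{yz}.
\]
The letters $xy$ here are all red, and the letters $yz$ are all blue.
Lemma~\ref{lem:Fock}(\ref{item:relation}) gives
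\[
 (Z_1^*Z_1)_{zz'}
 =\sum_{x\in X_0(i)}\sum_{y,y'\in X_1}
   \ell_{yz}^*\ell_{xy}^*\ell_{xy'}\ell_{y'z'}
 =(r+1)s\,\delta_{zz'}I.
\]
Thus $Z_1$ is $\sqrt{(r+1)s}$ times an isometry. The $(z,x)$ entry of
$Z_2^*$ is $\sum_y\ell_{zy}\ell_{yx}$. The same calculation, now with a sum
over $z\in X_2(j)$, gives $Z_2Z_2^*=rsI$. Hence $\|Z_2\|=\sqrt{rs}$.

If $e_1,\ldots,e_s$ are distinct letters of one color, then the row
$(\ell_{e_1},\ldots,\ell_{e_s})$ is an isometry from $\cF^s$ to $\cF$.
Each entry of $Z_3$ is such a row times the adjoint of another, so it has
norm at most one. By~\eqref{eq:relation} and~\eqref{eq:twist},
\[
 \ell_{yx}^*\ell_{yz}
 =\sum_{w\in X_3}\gamma(y,z,w,x)\,\ell_{xw}\ell_{zw}^*
 =\frac{E_{ij}}s\sum_{w\in X_3}\ell_{xw}\ell_{zw}^*.
\]
The $(x,z)$ entry of $Z_4$ is therefore
$E_{ij}\sum_w\ell_{xw}\ell_{zw}^*$, which also has norm at most one.
It follows that $\|Z_3\|,\|Z_4\|\leq\sqrt{r(r+1)}$.

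Combining these estimates, we obtain $\|B_{ij}\xi\|\geq\kappa\|\xi\|$ for
all $\xi\in\cF^r$, where
\[
 \kappa=\sqrt s\bigl(\sqrt{r+1}-\sqrt r\bigr)-2\sqrt{r(r+1)}
 >\frac{\sqrt s}{2\sqrt{r+1}}-2(r+1)\geq0
\]
by~\eqref{eq:parameters}. Hence $B_{ij}^*B_{ij}\geq\kappa^2I$ is invertible
in the $C^*$-algebra $\cA^{r\times r}$, and
$(B_{ij}^*B_{ij})^{-1}B_{ij}^*$ is the required left inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
The algebra $\cA$ is tracial by Lemma~\ref{lem:trace}. Let
\[
 U_i=(c_{xy})_{x\in X_0(i),\,y\in X_1\cup X_3},
 \qquad
 V_j=(c_{yz})_{y\in X_1\cup X_3,\,z\in X_2(j)}.
\]
Then $U_iV_j=B_{ij}+B'_{ij}$. By Lemma~\ref{lem:equal}, this is zero if
$E_{ij}=-1$ and equals $2B_{ij}$ if $E_{ij}=1$. In the latter case it has
a left inverse by Lemma~\ref{lem:invertible}.
\end{proof}

\subsection{From sign patterns to capacity}

To obtain the constant $2$ without an error term, we apply
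Theorem~\ref{thm:pattern} after replacing each vertex of $D$ by a large
complete digraph.

\begin{theorem}\label{thm:representation}
Let $M$ be admissible for $D$, and let $\varepsilon>0$. Then $D$ has an
$(a,b)$-representation with $a/b\leq2\|M\|+\varepsilon$.
\end{theorem}

\begin{proof}
Fix an integer $r\geq1$, and put
\[
 h=16(r+1)^2,\qquad s=\bigl\lceil(r+1)(h\|M\|+2)\bigr\rceil,\qquad
 E=2I-M\otimes J,
\]
where $J$ has order $h$. The rows and columns of $E$ are indexed by
$V(D)\times[h]$. Its entries lie in $[-1,1]$, and its diagonal entries
equal $1$. Its entry in position $((i,u),(j,v))$ equals $-1$ if $i\to j$,
and also if $i=j$ and $u\neq v$. We have $\|E\|\leq h\|M\|+2$ and
$\|M\|\geq1$, so~\eqref{eq:parameters} holds.

Take the matrices $U_{(i,u)}$ and $V_{(i,u)}$ from
Theorem~\ref{thm:pattern}, and let $L_{(i,u)}$ be a left inverse of
$U_{(i,u)}V_{(i,u)}$. Define $P_i\in\cA^{hr\times2s}$ by stacking the $h$
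matrices $L_{(i,u)}U_{(i,u)}$ vertically. Define $Q_i\in\cA^{2s\times hr}$
by placing the $h$ matrices $V_{(i,u)}$ side by side. The $(u,v)$ block of
$P_iQ_j$ is $L_{(i,u)}U_{(i,u)}V_{(j,v)}$. Hence $P_iQ_i=I$, and
$P_iQ_j=0$ if $i\to j$. This is a $(2s,hr)$-representation, and
\[
 \frac{2s}{hr}
 \leq\frac{2(r+1)}r\Bigl(\|M\|+\frac2h\Bigr)+\frac2{hr}.
\]
The right-hand side tends to $2\|M\|$ as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:representation} and Lemma~\ref{lem:rank}, a transitive
sequence has length at most $\prod_t(2\|M_t\|+\varepsilon)$ for every
$\varepsilon>0$. Letting $\varepsilon\to0$ proves the first assertion.
In particular, $w_k(D)\leq(2\|M\|)^k$ for all $k$, which
gives~\eqref{eq:main}.
\end{proof}

\begin{remark}\label{rem:inertia}
Theorem~\ref{thm:representation} also shows that the lower bound
of~\cite{CZ} depends on the weights being scalars. Let $G$ be a graph, and
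let the arcs of $D$ be its ordered nonadjacent pairs. Given an
$(a,b)$-representation of $D$, stack the $P_i$ into $P$, place the $Q_j$
side by side in $Q$, and put $A=PQ+Q^*P^*-2I$. This is a self-adjoint
matrix with entries in $\cA^{b\times b}$ that vanishes on the diagonal and
on the nonedges of $G$. Pass to the von Neumann algebra generated by $\cA$
in the representation defined by $\tau$. The form $A$ is negative definite
on $\ker Q$, so $Q$ is injective on the range of the spectral projection of
$A$ for $[0,\infty)$. By polar decomposition, this projection has trace at
most $a$. With the trace of $\cA^{b\times b}$ normalized to a state, the
nonnegative inertia of $A$ is thus at most $a/b$. For $G(n,1/2)$ this can be
made $O(\sqrt n)$, whereas scalar weights give $\Omega(n/\log n)$.
\end{remark}

\section{A directed ratio bound and applications}\label{sec:applications}

It remains to choose admissible matrices of small norm.

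\subsection{A directed ratio bound}

\begin{corollary}\label{cor:ratio}
Let $D$ have $n$ vertices. Let $F$ be a digraph on $V(D)$ that shares no arc
with $D$ and in which all indegrees and outdegrees equal $d\geq n/2$.
If $\sigma=\|A_F-(d/n)J\|$, then
\[
 \Sigma(D)\leq\frac{2n\sigma}d.
\]
\end{corollary}

\begin{proof}
The matrix $M=J-(n/d)A_F$ equals $1-n/d\in[-1,0]$ on the arcs of $F$ and
equals $1$ elsewhere. It is admissible for $D$ and has norm $n\sigma/d$.
\end{proof}

For Cayley digraphs, the same choice gives a bound for sets avoiding a
product of difference sets that need not be symmetric.

\begin{corollary}\label{cor:Cayley}
For $1\leq t\leq k$, let $\Gamma_t$ be a finite abelian group and let
$B_t\subseteq\Gamma_t\setminus\{0\}$ satisfy $|B_t|\geq|\Gamma_t|/2$.
Suppose that $|\sum_{b\in B_t}\psi(b)|\leq\beta_t|B_t|$ for every nontrivial
character $\psi$ of $\Gamma_t$. If no two distinct elements of
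$S\subseteq\prod_t\Gamma_t$ have their difference in
$\prod_t(B_t\cup\{0\})$, then
\[
 |S|\leq\prod_{t=1}^k2\beta_t|\Gamma_t|.
\]
\end{corollary}

\begin{proof}
Let $F_t$ be the Cayley digraph of $B_t$, and let $x\to y$ in $D_t$ if
$y-x\notin B_t\cup\{0\}$. Then $S$ is a Sperner code for
$D_1,\ldots,D_k$. The characters diagonalize the admissible matrix
$J-(|\Gamma_t|/|B_t|)A_{F_t}$, so its norm is at most
$\beta_t|\Gamma_t|$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Applications to tournaments and squares}

For an odd prime power $q$, let $\chi$ be the quadratic character of $\F_q$,
with $\chi(0)=0$. Let $D_q$ be the digraph on $\F_q$ in which $x\to y$ if
$\chi(y-x)=-1$. If $q\equiv3\pmod4$, this is the Paley tournament, up to
the relabelling $x\mapsto-x$. The matrix $C_q=(\chi(y-x))_{x,y}$ satisfies
the standard identity $C_qC_q\tp=qI-J$. Hence
\begin{equation}\label{eq:paley}
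 M_q=I-C_q\text{ is admissible for }D_q,
 \qquad\|M_q\|\leq1+\sqrt q.
\end{equation}

\subsubsection{Tournaments}

\begin{proof}[Proof of Theorem~\ref{thm:tournaments}]
For part~\ref{item:random}, let $M$ equal $1$ on the diagonal and on the
arcs, and $-1$ elsewhere. If $D$ is a random tournament, then
$\sqrt{-1}\,(M-I)$ is a Hermitian matrix with zero diagonal whose entries
above the diagonal are independent and uniform on $\{\pm\sqrt{-1}\}$.
If $D$ is a random digraph, then $M$ differs from a matrix of independent
uniform signs by a diagonal matrix of norm at most $2$. Random matrices of
both kinds have norm $(2+o(1))\sqrt n$ with probability tending to
one~\cite[Chapter~5]{BaiSilverstein}. The claim follows
from~\eqref{eq:main}.

For part~\ref{item:paley}, we have $\chi(-1)=-1$, so $C_q\tp=-C_q$ and
$M_qM_q\tp=(q+1)I-J$. Thus $\|M_q\|=\sqrt{q+1}$, which gives the upper
bound. For distinct $x,y\in\F_q$, one of $y-x$ and $x-y$ is a nonsquare.
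Hence $\{(x,-x):x\in\F_q\}$ is a Sperner code, and
$\Sigma(D_q)\geq\sqrt q$.
\end{proof}

\begin{remark}\label{rem:limits}
Let $D$ be the transitive tournament on $[n]$. Tuples with a common
coordinate sum form a Sperner code, so $w_k(D)\geq n^k/(nk)$ and
$\Sigma(D)=n$. The admissible matrix $I+A_D-A_D\tp$ is skew-circulant, with
eigenvalues $2/(1-\zeta)$ for $\zeta^n=-1$. Its norm is
$1/\sin(\pi/2n)\sim2n/\pi$. The best constant in~\eqref{eq:main} therefore
lies between $\pi/2$ and $2$.

Lemma~\ref{lem:rank} cannot give a bound below $\sqrt n$ for any
$n$-vertex tournament $D$. Indeed, if $(P_i,Q_i)$ is an
$(a,b)$-representation of $D$, then $(Q_i^*,P_i^*)$ is one of the reversed
tournament. The $n$ pairs $(i,i)$ form a Sperner code for these two
tournaments, so $n\leq(a/b)^2$.
\end{remark}

\subsubsection{Square differences}

\begin{proof}[Proof of Theorem~\ref{thm:squares}]
Let $p_1,\ldots,p_k$ be the odd prime factors of $m$, and suppose that no
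two distinct elements of $S\subseteq\Z/m\Z$ differ by a square. Every
residue modulo $2$ is a square. By the Chinese remainder theorem, for all
distinct $x,y\in S$ there is therefore a $t$ such that $y-x$ is a nonsquare
modulo $p_t$. So reduction modulo $p_1,\ldots,p_k$ maps $S$ injectively onto
a Sperner code for $D_{p_1},\ldots,D_{p_k}$. Theorem~\ref{thm:main}
and~\eqref{eq:paley} give
\[
 |S|\leq\prod_{t=1}^k2\bigl(1+\sqrt{p_t}\bigr)\leq4^k\sqrt m.
\]
Finally, $k!\leq m$ implies $k=O(\log m/\log\log m)$.
\end{proof}

The restriction $|M_{ij}|\leq1$ is what makes $T$ a contraction on the
subspaces $H_{xz}$ with $x\in X_0\cup X_2$, and we have not been able to
remove it. Doing so would extend Corollary~\ref{cor:ratio} to all degrees
$d$, and Theorem~\ref{thm:squares} to higher even powers. Does
$\Sigma(D)\leq2\|M\|$ hold for every real matrix $M$ that equals $1$ on the
diagonal and on the arcs of $D$?

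\end{document}
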